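\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Positive Ricci curvature without closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the soul theorem, a complete noncontractible manifold of nonnegative sectional curvature has a closed geodesic. We show that the same statement for nonnegative Ricci curvature is true exactly in dimensions at most three. The four-dimensional counterexample is a metric of positive Ricci curvature on the plane bundle of Euler number four over the two-sphere, and all of its geodesics are unbounded. Thus even a sphere of nonzero self-intersection does not force a closed geodesic. The negative part of the sectional curvature can be made smaller than any prescribed positive function, so the curvature hypothesis in Thorbergsson's existence theorem is optimal. We also show that every complete manifold of nonnegative Ricci curvature is homotopy equivalent to a complete manifold of positive Ricci curvature with no compact minimal submanifold.
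\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,g)$ be a complete connected Riemannian manifold. By a geodesic we always mean a nonconstant geodesic defined on the whole real line. A geodesic is \emph{trapped} if its image lies in a compact set, and $g$ is \emph{non-trapping} if it has no trapped geodesic. In particular, a non-trapping metric has no closed geodesic.

If $X$ is compact and of positive dimension, the theorem of Lyusternik and Fet \cite{LF} provides a closed geodesic. Two standard examples show that this fails for open manifolds. The first is Euclidean space, which is contractible. The second is the metric $dt^2+e^{2t}g_N$ on $\R\times N$. It can have any homotopy type, but its Ricci curvature is negative in the $t$-direction, and every compact subset can be translated off itself. One may hope that closed geodesics reappear under a hypothesis, geometric or topological, which excludes both examples.

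\bigskip

\noindent\emph{Closed geodesics on open manifolds:} The model result comes from the soul theorem of Cheeger and Gromoll \cite{CG}. An open manifold with $\sec\geq 0$ is diffeomorphic to the normal bundle of a compact totally geodesic submanifold, and so it has a closed geodesic unless it is contractible. Thorbergsson \cite{Tho} proved that it is enough to assume $\sec\geq0$ outside a compact set. Benci and Giannoni \cite{BG} found a closed geodesic when $\limsup\sec\leq0$ at infinity and the free loop space has homology in a sufficiently high degree. Asselle and Mazzucchelli \cite{AM} weakened this curvature condition to the absence of close conjugate points at infinity. Dey \cite{Dey} has treated manifolds containing a bounded concave domain, under a condition on fundamental groups. Much more is known for surfaces \cite{Tho,Ban}. For instance, if two closed curves on a complete surface have nonzero intersection number, then a length-minimizing sequence in the free homotopy class of one of them cannot leave a bounded set, and there is a closed geodesic whatever the metric.

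For Ricci curvature, Sormani \cite{Sor} showed that if $X$ is open and $\Ric>0$, then every loop can be homotoped out of every compact set. This does not exclude closed geodesics. In Nabonnand's metric of positive Ricci curvature on $S^1\times\R^3$ \cite{Nab}, the loops slide to infinity but the central circle is a closed geodesic. These results leave the following two questions open; as far as we know, neither has been answered before.

\begin{question}\label{q:main}
Let $X$ be a complete Riemannian manifold. Must $X$ have a closed geodesic
\begin{enumerate}
\item[(a)] if it is noncontractible and $\Ric\geq0$?
\item[(b)] if it contains two compact cycles with nonzero intersection number?
\end{enumerate}
\end{question}

Our goal is to answer both. For (a) the answer is as follows.

\begin{thm}\label{thm:sharp}
If $n\leq3$, every complete noncontractible $n$-manifold with $\Ric\geq0$ has a closed geodesic. For every $n\geq4$ there is a complete noncontractible $n$-manifold with $\Ric>0$ and no closed geodesic.
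\end{thm}

The first sentence follows quickly from Liu's classification of three-manifolds with $\Ric\ge 0$ \cite{Liu}. The second comes from two constructions, which we summarize here and state in full later.

\begin{thm}[cf.\ Theorem \ref{thm:four}]\label{thm:introfour}
Let $Y$ be the plane bundle of Euler number $4$ over $S^2$, and let $\kappa$ be any positive continuous function on $Y$. Then $Y$ carries a complete non-trapping metric with $\Ric>0$ and $\sec\geq-\kappa$.
\end{thm}

\begin{thm}[cf.\ Theorem \ref{thm:high}]\label{thm:introhigh}
If $Q$ carries a complete metric with $\Ric\geq0$, then $Q\times\R^4$ carries a complete non-trapping metric with $\Ric>0$ and no compact minimal submanifold of positive dimension.
\end{thm}

Theorem \ref{thm:introfour} is the harder of the two. The zero section of $Y$ has self-intersection $4$, so this theorem also gives a negative answer to (b). It shows as well that Thorbergsson's hypothesis cannot be relaxed to any decay condition on the negative part of the curvature.

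\subsection{Fixed data for the four-dimensional example}

Let $G=\SO(3)$. Throughout, $(i,j,k)$ denotes a cyclic permutation of $(1,2,3)$. Let $E_1,E_2,E_3$ be the left-invariant vector fields for which $\exp(tE_i)$ is the rotation by angle $t$ about the $i$-th axis, so that $[E_j,E_k]=E_i$. Let $\sigma_1,\sigma_2,\sigma_3$ be the dual coframe. The circle $T=\R/2\pi\mathbb Z$ acts freely on $G\times\C$ by
\begin{equation}\label{eq:action}
t\cdot(U,v)=\bigl(U\exp(tE_1),\,e^{-2it}v\bigr),
\end{equation}
and we set $Y=(G\times\C)/T$. This is a complex line bundle over $G/T=S^2$. With $e^{-it}$ in place of $e^{-2it}$ one obtains $TS^2$, so $Y=TS^2\otimes_\C TS^2$ has Euler number $4$. The function $r=|v|$ descends to a proper function on $Y$, and $Z=\{r=0\}$ is the zero section.

\subsection{Hamiltonian preliminaries}\label{sec:prelim}

For a covector on $G\times\C$, let $m_i$ be its value on $E_i$, and let $P\in\C$ be the momentum conjugate to $v$. We write
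\[
m=(m_1,m_2,m_3),\qquad \xi=m_2+im_3 .
\]
A left $G$-invariant metric on $G\times\C$ corresponds to a Hamiltonian $H(v,P,m)$ which is a positive definite quadratic form in $(P,m)$. Apart from the equation for $U\in G$, which decouples, Hamilton's equations are
\begin{equation}\label{eq:hamilton}
\dot v=\nabla_PH,\qquad \dot P=-\nabla_vH,\qquad \dot m=m\times\nabla_mH .
\end{equation}
The cotangent lift of \eqref{eq:action} is the Hamiltonian flow of $m_1-2\im(\bar vP)$. It acts by
\begin{equation}\label{eq:rotation}
(v,P,m_1,\xi)\longmapsto(e^{-2it}v,\,e^{-2it}P,\,m_1,\,e^{-it}\xi).
\end{equation}
If $H$ is invariant under \eqref{eq:rotation}, there is a unique metric on $Y$ which makes $G\times\C\to Y$ a Riemannian submersion. Its geodesics are the projections of the horizontal geodesics, that is, of those satisfying
\begin{equation}\label{eq:constraint}
m_1=2\im(\bar vP).
\end{equation}
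The choice $2H=|m|^2+|P|^2$ gives a metric $g_0$ on $Y$. It has $\sec\geq0$ by O'Neill's formula, and is the standard nonnegatively curved metric on a homogeneous vector bundle \cite{CG}.

\subsection{Why Euler Number Four?}

The following heuristic explains the construction and is not used in the proofs.

The great circles of $Z$ are closed geodesics of $g_0$. To destroy them, we would like to perturb the metric so that each becomes shorter when pushed off $Z$ in some normal direction. Since $Z\cdot Z\neq0$, that direction cannot be a function of the point of $Z$ alone. It may, however, depend on the tangent direction $\xi$ of the circle. A metric is quadratic in $\xi$, and the quadratic map $\xi\mapsto\xi^2$ takes nonzero tangent vectors to nonzero normal vectors when the normal bundle is $TS^2\otimes_\C TS^2$. This suggests perturbing the Hamiltonian by a multiple of $\re(\bar v\xi^2)$.

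The same first-order behavior occurs along the central sphere of the Atiyah--Hitchin metric, whose simply connected version lives on $Y$ \cite{AH}. As for that metric \cite{AH,GM}, the geodesic equations describe a rigid body whose moments of inertia depend on $r$. The Atiyah--Hitchin metric does have closed geodesics \cite{BM}, so the difficulty is to avoid creating new ones away from $Z$. We do this by arranging two things. First, the only principal axis whose rotation is attracted towards $Z$ is the intermediate, unstable one. Second, this attraction decays so fast that a body which turns towards that axis reaches escape velocity on the way.

\subsection{Organization of the Paper}

\begin{enumerate}
\item[\S\ref{sec:family}] We define metrics $g_\eps$ on $Y$ in terms of one function of one variable, and write down their geodesic equations.
\item[\S\ref{sec:statement}] We state Theorem \ref{thm:four} and draw some consequences.
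\item[\S\ref{sec:escape}] We prove that $g_\eps$ is non-trapping for small $\eps>0$.
\item[\S\ref{sec:curvature}] We estimate the curvature and finish the proof of Theorem \ref{thm:four}.
\item[\S\ref{sec:high}] We give the higher-dimensional construction and prove Theorem \ref{thm:sharp}.
\end{enumerate}
The curvature formul{\ae} that we need are derived in Appendix \ref{app}.

\section{The Family of Metrics}\label{sec:family}

In this section we extend the perturbation $\re(\bar v\xi^2)$ from a neighborhood of $Z$ to all of $Y$.

\subsection{Profiles}

Given a smooth function $W:\R\to(0,\infty)$, we write, for $r\geq0$,
\[
u(r)=-W'(-r),\qquad w(r)=-W'(r),\qquad \eta(r)=W(r)+|w(r)|+|w'(r)|.
\]

\begin{defn}\label{def:profile}
The function $W$ is a \emph{profile} if
\begin{enumerate}
\item[(W1)] $0<w\leq u\leq1$ on $[0,\infty)$, and $u=w=1$ on $[0,\frac12]$;
\item[(W2)] $u(r)=r^{-2}$ for $r\geq2$;
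\item[(W3)] $\eta(r)\leq r^{-6}$ for $r\geq2$.
\end{enumerate}
\end{defn}

A profile is strictly decreasing and tends to $0$ at $+\infty$. Hence $W\leq\int_0^\infty(u+w)\leq5$.

\begin{lem}\label{lem:profile}
For every continuous $\kappa:[0,\infty)\to(0,\infty)$ there is a profile with $\eta\leq\kappa$ on $[2,\infty)$.
\end{lem}

\begin{proof}
We may assume that $\kappa(r)\leq r^{-6}$ for $r\geq2$. Choose a smooth function $u:[0,\infty)\to(0,1]$ which equals $1$ on $[0,\frac12]$ and $r^{-2}$ on $[2,\infty)$. Let $(\chi_l)_{l\geq0}$ be a smooth partition of unity on $[0,\infty)$ with $\supp\chi_l\subset(l-1,l+1)$ and $\chi_0=1$ on $[0,\frac12]$. Put $w=u\sum_lt_l\chi_l$, where $t_0=t_1=1$ and the numbers $t_l\in(0,1]$, $l\geq2$, are so small that
\[
t_l\Bigl(\int_r^\infty u\chi_l+(u\chi_l)(r)+|(u\chi_l)'(r)|\Bigr)\leq2^{-l}\kappa(r)\qquad\text{for all }r\geq2.
\]
This is possible because the bracket is bounded and vanishes for $r\geq l+1$. The function equal to $w(s)$ for $s\geq0$ and to $u(-s)$ for $s\leq0$ is smooth. Let $W(s)$ be its integral over $[s,\infty)$. The terms $l=0,1$ do not contribute to $\eta$ on $[2,\infty)$, so $W$ has the required properties.
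\end{proof}

\subsection{Definition of the metrics}

Fix a profile $W$. Define
\begin{equation}\label{eq:q}
q(v,\xi)=\frac{W(-r)+W(r)}2\,|\xi|^2+\frac{W(-r)-W(r)}{2r}\,\re(\bar v\xi^2).
\end{equation}
For $r\leq\frac12$ this is $W(0)|\xi|^2+\re(\bar v\xi^2)$, so $q$ is smooth. It is invariant under \eqref{eq:rotation}. Where $v=re^{i\theta}\neq0$ we put
\[
M_1=m_1,\qquad M_2+iM_3=e^{-i\theta/2}\xi .
\]
The pair $(M_2,M_3)$ is defined up to a common sign, and
\begin{equation}\label{eq:qpolar}
q=W(-r)M_2^2+W(r)M_3^2 .
\end{equation}
In particular $0\leq q\leq5|\xi|^2$.

\begin{defn}
For $0\leq\eps\leq\frac1{10}$, let $g_\eps$ be the $G$-invariant metric on $Y$ associated, as in Section \ref{sec:prelim}, with
\[
2H_\eps=|m|^2+|P|^2-\eps\,q(v,\xi).
\]
\end{defn}

The metric $g_\eps$ depends smoothly on $\eps$. Since $(1-5\eps)H_0\leq H_\eps\leq H_0$, we have
\begin{equation}\label{eq:bilip}
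g_0\leq g_\eps\leq(1-5\eps)^{-1}g_0 .
\end{equation}
Equations \eqref{eq:hamilton} become
\begin{equation}\label{eq:cartesian}
\dot v=P,\qquad\dot P=\frac\eps2\nabla_vq,\qquad\dot m=-\frac\eps2\,m\times\nabla_mq .
\end{equation}

\subsection{Polar form}

Where $r>0$, the constraint \eqref{eq:constraint} says that $P=e^{i\theta}\bigl(p+\frac{iM_1}{2r}\bigr)$ with $p\in\R$. Then $2H_\eps=p^2+AM_1^2+BM_2^2+CM_3^2$, where
\begin{equation}\label{eq:ABC}
A=1+\frac1{4r^2},\qquad B=1-\eps W(-r),\qquad C=1-\eps W(r).
\end{equation}
Thus, on the double cover $G\times(0,\infty)\to Y\setminus Z$ given by $(U,r)\mapsto[U,r]$,
\begin{equation}\label{eq:metric}
g_\eps=dr^2+A^{-1}\sigma_1^2+B^{-1}\sigma_2^2+C^{-1}\sigma_3^2 .
\end{equation}
It follows that $r$ is the distance to $Z$ and that $g_\eps$ is complete. For $\eps>0$ and $r>0$,
\begin{equation}\label{eq:order}
\tfrac12\leq B<C<A .
\end{equation}

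\begin{lem}\label{lem:polar}
Where $r>0$, a solution of \eqref{eq:cartesian} and \eqref{eq:constraint} satisfies
\begin{gather}
\dot r=p,\qquad\dot p=f_1M_1^2+f_2M_2^2-f_3M_3^2,\label{eq:radial}\\
\dot M_1=(C-B)M_2M_3,\qquad\dot M_2=(A-C)M_1M_3,\qquad\dot M_3=-(A-B)M_1M_2,\label{eq:euler}
\end{gather}
where $f_1=\frac1{4r^3}$, $f_2=\frac\eps2u(r)$ and $f_3=\frac\eps2w(r)$.
\end{lem}

\begin{proof}
From $\dot v=P$ we get $\dot r=p$ and $\dot\theta=M_1/(2r^2)$. The radial component of the second equation in \eqref{eq:cartesian} is $\ddot r=r\dot\theta^2+\frac\eps2\partial_rq$, which gives \eqref{eq:radial}. By \eqref{eq:qpolar}, the components of $\dot m$ in the frame that defines the $M_i$ are
\[
\eps\bigl((W(-r)-W(r))M_2M_3,\ W(r)M_1M_3,\ -W(-r)M_1M_2\bigr).
\]
The rotation of this frame adds $\frac12\dot\theta\,(0,M_3,-M_2)$, and \eqref{eq:euler} follows.
\end{proof}

\section{Non-trapping theorem in dimension four}\label{sec:statement}

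Here is the precise form of the four-dimensional result. It is proved in the next two sections.

\begin{thm}[Non-trapping theorem]\label{thm:four}
Let $\kappa:[0,\infty)\to(0,\infty)$ be continuous, and let $W$ be a profile with $\eta\leq\kappa$ on $[2,\infty)$. For all sufficiently small $\eps>0$, the complete metric $g_\eps$ on $Y$ has the following properties:
\begin{enumerate}
\item it is non-trapping, and in particular has no closed geodesic;
\item $\Ric>0$;
\item $\sec\geq-\kappa(r)$;
\item it has bounded curvature and linear volume growth.
\end{enumerate}
\end{thm}

Theorem \ref{thm:introfour} follows from this and Lemma \ref{lem:profile}, after replacing the given function on $Y$ by its minimum over each level set of $r$.

\begin{cor}\label{cor:intersection}
In every dimension $4l$ with $l\geq1$, there is a complete simply connected manifold with $\Ric>0$ and no closed geodesic which contains a compact $2l$-dimensional submanifold of nonzero self-intersection. Such a manifold is not homeomorphic to any product $\R\times N$.
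\end{cor}

\begin{proof}
Take the Riemannian product $Y^l$. A trapped geodesic in it would project to a trapped geodesic in at least one factor. The submanifold $Z^l$ has self-intersection $4^l$. In $\R\times N$, on the other hand, every compact cycle can be translated off itself.
\end{proof}

\begin{rem}[Comparison with the existence theorems]
By \eqref{eq:bilip}, the non-trapping metrics $g_\eps$ converge to the nonnegatively curved metric $g_0$ uniformly on $Y$, and they converge smoothly on compact sets. Statement (3) shows that in Thorbergsson's theorem, the condition $\sec\geq0$ outside a compact set cannot be replaced by $\sec\geq-\kappa$ for any positive function $\kappa$, even when $\Ric>0$. The free loop space of $Y\simeq S^2$ has homology in arbitrarily high degrees. So the conditions at infinity in \cite{BG,AM} cannot be replaced by (2)--(4) either.
\end{rem}

\section{Escape of geodesics}\label{sec:escape}

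In this section we prove Theorem \ref{thm:four}(1). The profile $W$ is fixed and $0<\eps\leq\frac1{10}$.

By \eqref{eq:cartesian}, $|m|$ is constant along a geodesic. If $m=0$, then $\dot v$ is a nonzero constant and the geodesic is not trapped. Otherwise we rescale time so that $|m|=1$. It therefore suffices to study \eqref{eq:cartesian} on the invariant closed set
\[
\mathcal P=\{(v,P,m)\in\C\times\C\times\R^3:\ |m|=1,\ m_1=2\im(\bar vP)\}.
\]
Call a solution in $\mathcal P$ \emph{trapped} if $v$ is bounded on $\R$. Since $H_\eps$ is conserved, a trapped solution lies in a compact subset of $\mathcal P$. The set of trapped solutions is preserved by the rotations \eqref{eq:rotation} and by the \emph{time reversal}
\[
(v,P,m)(t)\longmapsto(v,-P,-m)(-t).
\]

\subsection{Reduction to a cross-section}

Consider the closed set
\[
\Sigma=\{(v,P,m)\in\mathcal P:\ \re(\bar v\xi^2)=|v||\xi|^2\}=\{r=0\}\cup\{r>0,\ M_3=0\}.
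\]
It is preserved by rotations and by time reversal.

\begin{prop}\label{prop:section}
If there is a trapped solution, then there is a trapped solution which meets $\Sigma$.
\end{prop}

\begin{proof}
Let $K$ be the closure of a trapped solution. It is compact and invariant, so every solution in $K$ is trapped. Suppose that $K\cap\Sigma=\emptyset$. Then $\Phi=M_1M_2/M_3$ is a well-defined smooth function near $K$. By \eqref{eq:euler},
\[
\dot\Phi=(C-B)M_2^2+(A-C)M_1^2+(A-B)\Phi^2 ,
\]
and the three coefficients are positive by \eqref{eq:order}. Consider the solution which starts at a maximum point of $\Phi|_K$. Along it $\Phi$ is constant for $t\geq0$, so $M_1=M_2=0$ and $M_3^2=1$. Then \eqref{eq:radial} gives $\ddot r=-f_3\leq-\min_Kf_3<0$ for all $t\geq0$. This is impossible since $r>0$.
\end{proof}

We will show that all solutions which meet $\Sigma$ escape, using the following criterion.

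\begin{lem}[Escape velocity]\label{lem:escape}
If at some time a solution in $\mathcal P$ has $r>0$, $p>0$ and $p^2>\eps W(r)$, then it is not trapped.
\end{lem}

\begin{proof}
By \eqref{eq:radial} we have $\dot p\geq-f_3$. So, for as long as $p>0$,
\[
\frac d{dt}\bigl(p^2-\eps W(r)\bigr)=2p\,(\dot p+f_3)\geq0 .
\]
Hence $p^2$ stays above the initial, positive value of $p^2-\eps W(r)$. Thus $p$ is bounded below by a positive constant at all later times, and $r\to\infty$.
\end{proof}

\subsection{Escape far from the zero section}

\begin{prop}\label{prop:far}
A solution which meets $\Sigma$ at a point with $r\geq17$ is not trapped.
\end{prop}

\begin{proof}
We may assume that $r(0)\geq17$ and $M_3(0)=0$, and after time reversal that $p(0)\geq0$. Let $[0,t_1)$ be the maximal interval on which $r>2$ and $M_3^2<\frac12$. For $r\geq2$, conditions (W2) and (W3) give
\[
f_2=\frac{\eps}{2r^2},\qquad 2f_3\leq\eps r^{-6}\leq\min(f_1,f_2).
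\]
On $[0,t_1)$ we have $M_3^2<M_1^2+M_2^2$, and therefore
\begin{equation}\label{eq:push}
\dot p\geq\tfrac12\bigl(f_1M_1^2+f_2M_2^2\bigr)>0 .
\end{equation}
So $p$ is positive and increasing on $(0,t_1)$. If $t_1=\infty$, then $r\to\infty$ and we are done.

Suppose that $t_1<\infty$, and put $r_1=r(t_1)$. Since $r$ is increasing, $17\leq r\leq r_1$ on $[0,t_1]$, and $M_3(t_1)^2=\frac12$. On this interval $A-B=\frac1{4r^2}+\eps W(-r)\leq1$, so $|\dot M_3|\leq|M_1M_2|$ by \eqref{eq:euler}. Now \eqref{eq:push} and the inequality of arithmetic and geometric means give
\[
\dot p\geq\sqrt{f_1f_2}\,|M_1M_2|\geq\Bigl(\frac\eps{8r_1^5}\Bigr)^{1/2}|\dot M_3| .
\]
Integrating from $0$ to $t_1$, and using $r_1>16$ and (W3), we obtain
\[
p(t_1)^2\geq\frac\eps{16\,r_1^5}>\frac\eps{r_1^6}\geq\eps W(r_1).
\]
Lemma \ref{lem:escape} applies.
\end{proof}

\subsection{Escape near the zero section}

For bounded $r$ we pass to a limit as $\eps\to0$. In this limit $m$ is constant and $v$ moves in the plane under a force proportional to $\nabla_vq$. We need one property of this force.

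\begin{lem}\label{lem:force}
Let $x=\re v$ and $\xi=\pm1$. Then $\partial_xq(v,\xi)>0$ on the half-plane $x\geq0$.
\end{lem}

\begin{proof}
At $v=0$ we have $\partial_xq=1$. Elsewhere $q=W(-r)\cos^2\frac\theta2+W(r)\sin^2\frac\theta2$ and $\partial_x=\cos\theta\,\partial_r-r^{-1}\sin\theta\,\partial_\theta$. Hence
\[
\partial_xq=\cos\theta\,\bigl(u\cos^2\tfrac\theta2-w\sin^2\tfrac\theta2\bigr)+\frac{W(-r)-W(r)}{2r}\sin^2\theta .
\]
Since $w\leq u$ and $\cos\theta\geq0$, the first term is at least $u\cos^2\theta$. The coefficient of $\sin^2\theta$ is positive because $W$ is strictly decreasing.
\end{proof}

\begin{prop}\label{prop:near}
If $\eps>0$ is sufficiently small, then no solution which meets $\Sigma$ at a point with $r\leq17$ is trapped.
\end{prop}

\begin{proof}
Suppose otherwise. Then there are $\eps_n\to0$ and trapped solutions $(v_n,P_n,m^{(n)})$ for $H_{\eps_n}$ which lie in $\Sigma\cap\{r\leq17\}$ at $t=0$. By the definition of $\Sigma$, after a rotation we may assume that $\xi_n(0)$ is real and that $v_n(0)$ is real and nonnegative. After time reversal we may also assume that $\re P_n(0)\geq0$. Put
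\[
s_n=\max\bigl(|P_n(0)|,\sqrt{\eps_n}\bigr),\qquad\delta_n=\eps_n/s_n^2\in(0,1],
\]
and let a prime denote differentiation with respect to $\tau=s_nt$. Then \eqref{eq:cartesian} reads
\[
v''=\frac{\delta_n}2\nabla_vq(v,\xi),\qquad m'=-\frac{\eps_n}{2s_n}\,m\times\nabla_mq(v,\xi).
\]
Here $\eps_n/s_n\leq\sqrt{\eps_n}\to0$, and the initial data satisfy $|v|\leq17$, $|v'|\leq1$ and $|m|=1$. Pass to a subsequence along which the initial data converge and $\delta_n\to\delta\in[0,1]$. In the limiting system $m$ is constant, $\xi$ is real, and
\begin{equation}\label{eq:limit}
v''=\frac\delta2\nabla_vq(v,\xi),\qquad\re v(0)\geq0,\quad\re v'(0)\geq0 .
\end{equation}
The gradient $\nabla_vq$ is bounded by (W1), so the solution $v$ of \eqref{eq:limit} exists for all $\tau$. By continuous dependence on parameters and initial data, $(v_n,v_n')\to(v,v')$ uniformly on bounded $\tau$-intervals.

We claim that $\rho=|v|$ satisfies $\rho(\tau)\geq c\tau$ for some $c>0$ and all large $\tau$.

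If $\delta=0$, then $s_n=|P_n(0)|$ for large $n$. So $|v'(0)|=1$ and $v''=0$, and the claim holds.

If $\delta>0$, then $s_n=(\eps_n/\delta_n)^{1/2}\to0$. By \eqref{eq:constraint}, $|m_1^{(n)}(0)|\leq34\,s_n\to0$, so $\xi=\pm1$. Lemma \ref{lem:force} shows that $x=\re v$ satisfies $x''>0$ whenever $x\geq0$. Since $x(0)\geq0$ and $x'(0)\geq0$, the derivative $x'$ is positive and increasing for all $\tau>0$. This proves the claim.

By the claim, $\rho'\geq c/2$ at arbitrarily large times, while $W(\rho(\tau))\to0$. So there is a time $\tau_*$ at which
\[
\rho>0,\qquad\rho'>0,\qquad(\rho')^2>\delta\,W(\rho).
\]
For large $n$, the same strict inequalities hold at $\tau_*$ for $\rho_n=|v_n|$ and $\delta_n$. In the original time variable $p=s_n\rho_n'$, so $p>0$ and $p^2>\eps_nW(r)$. By Lemma \ref{lem:escape} the $n$-th solution is not trapped, which is a contradiction.
\end{proof}

\section{Computation of the curvature}\label{sec:curvature}

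In this section we use the notation $h_i,\lambda_i,\mu_i,K_i,L_i,N_i$ of Appendix \ref{app}. By \eqref{eq:metric}, the metric $g_\eps$ has
\[
a_1=\frac{2r}{\sqrt{1+4r^2}},\qquad a_2=B^{-1/2},\qquad a_3=C^{-1/2}.
\]
Independently of $\eps$,
\begin{equation}\label{eq:K1}
h_1=\frac1{r(1+4r^2)},\qquad K_1=\frac{12}{(1+4r^2)^2}.
\end{equation}

\subsection{Curvature of the unperturbed metric}

\begin{lem}\label{lem:g0}
The metric $g_0$ has $\sec\geq0$ and $\Ric>0$.
\end{lem}

\begin{proof}
The first statement was noted in Section \ref{sec:prelim}. For $\eps=0$ we have $a_2=a_3=1$, and so $K_2=K_3=0$, $L_1=1-\frac34a_1^2$ and $L_2=L_3=\frac14a_1^2$. By \eqref{eq:ric}, the eigenvalues of the Ricci tensor on $Y\setminus Z$ are
\[
K_1,\qquad K_1+\tfrac12a_1^2,\qquad1-\tfrac12a_1^2,\qquad1-\tfrac12a_1^2 .
\]
All are at least $\min(K_1,\frac12)$. By continuity this bound holds along $Z$ as well.
\end{proof}

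\subsection{Curvature of the end}

Let $\bar g_\eps$ be the metric on $\{r\geq2\}$ obtained from $g_\eps$ by replacing $a_3$ with the constant $1$. Below, $c$ denotes positive constants which are independent of $r\geq2$ and of $\eps\in(0,\frac1{10}]$.

\begin{lem}\label{lem:gbar}
There are $R\geq2$ and $\eps_1>0$ such that, for $0<\eps\leq\eps_1$, the metric $\bar g_\eps$ has $\sec\geq0$ and $\Ric\geq\frac1{2r^4}$ on $\{r\geq R\}$.
\end{lem}

\begin{proof}
For $r\geq2$ we have $B'=-\eps r^{-2}$, and hence
\[
h_2=\frac\eps{2Br^2},\qquad K_2=\frac\eps{Br^3}\Bigl(1-\frac{3\eps}{4Br}\Bigr).
\]
Together with \eqref{eq:K1} and $\frac12\leq B\leq1$, this gives
\[
0<h_1\leq\frac1{r^3},\quad0<h_2\leq\frac\eps{r^2},\quad h_3=0,\qquad
K_1\geq\frac1{2r^4},\quad K_2\geq\frac\eps{2r^3},\quad K_3=0 .
\]
As $r\to\infty$ and $\eps\to0$, all $a_i$ tend to $1$ and all $h_i$ tend to $0$, so all $L_i$ tend to $\frac14$. We take $R$ so large and $\eps_1$ so small that $L_i\geq\frac18$. The Ricci bound now follows from \eqref{eq:ric}.

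The $\mu_i$ are bounded, so $|N_1-N_3|\leq c\,(r^{-3}+\eps r^{-2})$. Moreover,
\[
N_2-N_3=(\mu_3-\mu_2)h_1-(2\mu_1+\mu_3)h_2,\qquad|\mu_3-\mu_2|=\frac{a_2-a_2^{-1}}{a_1}\leq c\,\eps,
\]
so $|N_2-N_3|\leq c\,\eps r^{-2}$. After increasing $R$ and decreasing $\eps_1$, we therefore have
\[
(N_1-N_3)^2\leq\frac1{16r^4}\leq K_1L_1,\qquad(N_2-N_3)^2\leq\frac\eps{16r^3}\leq K_2L_2 .
\]
Following Thorpe \cite{Thorpe}, we subtract $2N_3\sum_ix_iy_i=0$ from \eqref{eq:sec}. This gives
\[
\sec=\sum_{i=1}^3\bigl(K_ix_i^2+2(N_i-N_3)x_iy_i+L_iy_i^2\bigr),
\]
and each of the three summands is nonnegative.
\end{proof}

\begin{prop}\label{prop:end}
For all sufficiently small $\eps>0$, the metric $g_\eps$ has bounded curvature, $\sec\geq-\eta(r)$ and $\Ric>0$ on $\{r\geq R\}$.
\end{prop}

\begin{proof}
The quantities $K_i,L_i,N_i$ are smooth functions of the coefficients $a_1,a_2,a_3>0$ and of their first two derivatives. For both $g_\eps$ and $\bar g_\eps$, and for all $r\geq2$, these arguments lie in one compact convex subset of the domain. In particular the curvature is bounded. Since $a_3=(1-\eps W(r))^{-1/2}$ and $w\leq1$,
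\[
|a_3-1|+|a_3'|+|a_3''|\leq c\,\eps\,\eta(r).
\]
So the values of $K_i,L_i,N_i$ for the two metrics differ by at most $c\,\eps\,\eta(r)$. By \eqref{eq:sec}, \eqref{eq:ric} and Lemma \ref{lem:gbar}, on $\{r\geq R\}$ the metric $g_\eps$ satisfies
\[
\sec\geq-c\,\eps\,\eta(r),\qquad\Ric\geq\frac1{2r^4}-c\,\eps\,\eta(r).
\]
Now take $\eps$ with $c\,\eps\leq1$, and use $\eta(r)\leq r^{-6}<\frac1{2r^4}$.
\end{proof}

\subsection{Proof of the non-trapping theorem}

\begin{proof}[Proof of Theorem \ref{thm:four}]
Propositions \ref{prop:section}, \ref{prop:far} and \ref{prop:near} prove (1). On $\{r\geq R\}$, statements (2) and (3) and the curvature bound in (4) follow from Proposition \ref{prop:end}, because $\eta\leq\kappa$ there. The compact set $\{r\leq R\}$ does not depend on $\eps$. On it $g_\eps\to g_0$ smoothly and $\kappa$ has a positive minimum, so the same statements follow for small $\eps$ from Lemma \ref{lem:g0}. Finally, $a_1a_2a_3$ has a finite positive limit as $r\to\infty$, so the volume growth is linear.
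\end{proof}

\section{Higher dimensions and Sharpness}\label{sec:high}

In this section we prove Theorems \ref{thm:introhigh} and \ref{thm:sharp}. From dimension five on, positive Ricci curvature is compatible with a translation symmetry on a noncontractible manifold, and this allows a much shorter construction.

\begin{thm}\label{thm:high}
Let $(Q,g_Q)$ be a complete Riemannian manifold with $\Ric\geq0$. Then $Q\times\R^4$ carries a complete metric $g$ with $\Ric>0$ and a vector field $V$ such that $\mathcal L_Vg=2Fg$ for a positive function $F$. This metric is non-trapping, and it admits no minimal immersion of a compact manifold without boundary of positive dimension.
\end{thm}

\subsection{A translation-invariant metric}

The first step is the doubly warped product of Nabonnand \cite{Nab} and B\'erard-Bergery \cite{BB}. We give explicit warping functions for completeness.

\begin{lem}\label{lem:warped}
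The manifold $\R^3\times Q\times\R$ carries a complete metric $\hat g$ with $\Ric>0$ which is invariant under translation of the last coordinate $t$.
\end{lem}

\begin{proof}
Let $d=\dim Q+1$ and $\beta=\frac1{8d}$, and let $s$ be the radial coordinate on $\R^3$. Put
\[
\hat g=ds^2+h^2g_{S^2}+f^2(g_Q+dt^2),\qquad h=s(1+s^2)^{-1/8},\quad f=(1+s^2)^{-\beta}.
\]
This is a smooth warped product of complete manifolds, and so it is complete. For $s>0$, its Ricci tensor is block diagonal with respect to the radial direction, $TS^2$ and $T(Q\times\R)$. We have $0<h'\leq1$ and $f'\leq0$. On unit vectors in the three blocks, the warped product formul{\ae} give, respectively,
\begin{align*}
\Ric&=-2\frac{h''}h-d\,\frac{f''}f=\frac{\frac74+(\frac18-\frac\beta2)s^2}{(1+s^2)^2},\\
\Ric&=-\frac{h''}h+\frac{1-h'^2}{h^2}-d\,\frac{h'f'}{hf}\geq-\frac{h''}h=\frac{\frac34+\frac3{16}s^2}{(1+s^2)^2},\\
\Ric&\geq-\frac{f''}f-(d-1)\frac{f'^2}{f^2}-2\frac{h'f'}{hf}=\frac{\beta\,(6+\frac12s^2)}{(1+s^2)^2}.
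\end{align*}
The right-hand sides are continuous and positive for all $s\geq0$.
\end{proof}

\subsection{A conformal perturbation}

\begin{proof}[Proof of Theorem \ref{thm:high}]
Write points as $(y,t)$ with $y\in\R^3\times Q$, and let $n=\dim Q+4$. The smallest Ricci eigenvalue of $\hat g$ is a positive continuous function $\lambda(y)$. For $g=e^{2\varphi}\hat g$ we have
\[
\Ric_g=\Ric_{\hat g}-(n-2)(\nabla^2\varphi-d\varphi\otimes d\varphi)-\bigl(\Delta\varphi+(n-2)|d\varphi|^2\bigr)\hat g ,
\]
with derivatives and norms taken with respect to $\hat g$. So there is a constant $c_n>0$ such that $g$ is complete and has $\Ric>0$ whenever
\begin{equation}\label{eq:small}
|\varphi|+|d\varphi|+|\nabla^2\varphi|\leq c_n\min(1,\lambda).
\end{equation}
Let $(\chi_l)_{l\geq1}$ be a locally finite smooth partition of unity on $\R^3\times Q$ with compact supports. Since $\hat g$ is invariant under translation of $t$, each function $\chi_l(y)\arctan t$ has finite $C^2$-norm. Also $\lambda$ has a positive minimum on $\supp\chi_l$. So we can choose $t_l>0$ such that $t_l\chi_l(y)\arctan t$ satisfies \eqref{eq:small} with $2^{-l}c_n$ in place of $c_n$. Then $\psi=\sum_lt_l\chi_l$ is smooth and positive, and $\varphi=\psi(y)\arctan t$ satisfies \eqref{eq:small}. The field $V=\partial_t$ is a Killing field of $\hat g$, and hence
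\[
\mathcal L_Vg=2Fg,\qquad F=\frac{\psi(y)}{1+t^2}>0 .
\]

Along a unit speed geodesic $\gamma$ of $g$, the derivative of $g(V,\dot\gamma)$ is $F\circ\gamma$. If $\gamma$ were trapped, then $g(V,\dot\gamma)$ would be bounded on $\R$ while its derivative had a positive lower bound. So $g$ is non-trapping. If $S$ were a compact immersed minimal submanifold without boundary, of dimension $l\geq1$, then the first variation formula would give
\[
0=\int_S\operatorname{div}_SV=l\int_SF>0,
\]
which is absurd.
\end{proof}

\subsection{Proof of sharpness}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
For $n=4$ use Theorem \ref{thm:four}. For $n\geq5$ use Theorem \ref{thm:high} with $Q=S^{n-4}$.

Now let $n\leq3$, and let $X$ be complete and noncontractible with $\Ric\geq0$. If $X$ is compact, apply \cite{LF}. If $X$ is open, then $\sec\geq0$. For $n\leq2$ this is immediate. For $n=3$ it follows from Liu's theorem \cite{Liu}: a complete open three-manifold with $\Ric\geq0$ is either diffeomorphic to $\R^3$, or has universal cover isometric to the product of $\R$ and a surface of nonnegative curvature. By \cite{CG}, $X$ is then homotopy equivalent to a compact totally geodesic submanifold without boundary. This submanifold has positive dimension because $X$ is noncontractible, so it contains a closed geodesic by \cite{LF}.
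\end{proof}

\begin{rem}[Remaining cases]
The zero section of $(Y,g_\eps)$ is minimal, because its mean curvature vector is fixed by the isotropy groups. We do not know whether a noncontractible four-manifold with $\Ric>0$ can be free of all compact minimal submanifolds. Our methods also do not decide Question \ref{q:main}(a) for Ricci-flat metrics, or Question \ref{q:main}(b) for the other nontrivial plane bundles over $S^2$.
\end{rem}

\appendix

\section{Curvature of Diagonal Metrics}\label{app}

Here we derive the standard curvature formul{\ae} for a metric $dr^2+\sum_ia_i(r)^2\sigma_i^2$. Use the orthonormal frame $e_0=\partial_r$, $e_i=E_i/a_i$, and put
\[
h_i=\frac{a_i'}{a_i},\qquad\lambda_i=\frac{a_i}{a_ja_k},\qquad\mu_i=\frac{\lambda_j+\lambda_k-\lambda_i}2 .
\]
On a level set of $r$ we have $[e_j,e_k]=\lambda_ie_i$. By the Koszul formula, the Levi-Civita connection $D$ of the level set is given on this frame by $D_{e_i}e_l=\mu_i\,e_i\times e_l$; see \cite{Mil}. Hence the curvature operator of the level set is diagonal in the basis $e_j\wedge e_k$, with eigenvalues $\lambda_i\mu_i-\mu_j\mu_k$. The shape operator $S=\nabla e_0$ satisfies $Se_i=h_ie_i$.

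The radial curvature equation gives $R(e_i,e_0)e_0=K_ie_i$. The Gauss equation shows that the tangential part of the curvature operator is diagonal, with $\sec(e_j\wedge e_k)=L_i$. The Codazzi equation gives $R(e_j,e_k)e_0=(D_{e_j}S)e_k-(D_{e_k}S)e_j=N_ie_i$. Here
\begin{align*}
K_i&=-a_i''/a_i,\\
L_i&=\lambda_i\mu_i-\mu_j\mu_k-h_jh_k,\\
N_i&=\mu_j(h_k-h_i)+\mu_k(h_j-h_i).
\end{align*}
These determine the full curvature tensor. A tangent plane corresponds to a unit bivector $\sum_i(x_i\,e_i\wedge e_0+y_i\,e_j\wedge e_k)$ which satisfies the Pl\"ucker relation $\sum_ix_iy_i=0$. Its sectional curvature is
\begin{equation}\label{eq:sec}
\sec=\sum_{i=1}^3\bigl(K_ix_i^2+2N_ix_iy_i+L_iy_i^2\bigr).
\end{equation}
The components $N_i$ involve four distinct frame vectors, so they do not contribute to the Ricci tensor. That tensor is therefore diagonal, with
\begin{equation}\label{eq:ric}
\Ric(e_0,e_0)=K_1+K_2+K_3,\qquad\Ric(e_i,e_i)=K_i+L_j+L_k .
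\end{equation}

\begin{thebibliography}{99}

\bibitem{AM} L. Asselle and M. Mazzucchelli, \emph{On the existence of infinitely many closed geodesics on non-compact manifolds}, Proc. Amer. Math. Soc. \textbf{145} (2017), 2689--2697.

\bibitem{AH} M. Atiyah and N. Hitchin, \emph{The Geometry and Dynamics of Magnetic Monopoles}, Princeton University Press, 1988.

\bibitem{Ban} V. Bangert, \emph{Closed geodesics on complete surfaces}, Math. Ann. \textbf{251} (1980), 83--96.

\bibitem{BM} L. Bates and R. Montgomery, \emph{Closed geodesics on the space of stable two-monopoles}, Comm. Math. Phys. \textbf{118} (1988), 635--640.

\bibitem{BG} V. Benci and F. Giannoni, \emph{On the existence of closed geodesics on noncompact Riemannian manifolds}, Duke Math. J. \textbf{68} (1992), 195--215.

\bibitem{BB} L. B\'erard-Bergery, \emph{Quelques exemples de vari\'et\'es riemanniennes compl\`etes non compactes \`a courbure de Ricci positive}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{302} (1986), 159--161.

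\bibitem{CG} J. Cheeger and D. Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. \textbf{96} (1972), 413--443.

\bibitem{Dey} A. Dey, \emph{Existence of closed geodesics on certain non-compact Riemannian manifolds}, arXiv:2308.00217.

\bibitem{GM} G. W. Gibbons and N. S. Manton, \emph{Classical and quantum dynamics of BPS monopoles}, Nuclear Phys. B \textbf{274} (1986), 183--224.

\bibitem{Liu} G. Liu, \emph{3-manifolds with nonnegative Ricci curvature}, Invent. Math. \textbf{193} (2013), 367--375.

\bibitem{LF} L. A. Lyusternik and A. I. Fet, \emph{Variational problems on closed manifolds}, Dokl. Akad. Nauk SSSR \textbf{81} (1951), 17--18.

\bibitem{Mil} J. Milnor, \emph{Curvatures of left invariant metrics on Lie groups}, Adv. Math. \textbf{21} (1976), 293--329.

\bibitem{Nab} P. Nabonnand, \emph{Sur les vari\'et\'es riemanniennes compl\`etes \`a courbure de Ricci positive}, C. R. Acad. Sci. Paris S\'er. A \textbf{291} (1980), 591--593.

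\bibitem{Sor} C. Sormani, \emph{On loops representing elements of the fundamental group of a complete manifold with nonnegative Ricci curvature}, Indiana Univ. Math. J. \textbf{50} (2001), 1867--1883.

\bibitem{Tho} G. Thorbergsson, \emph{Closed geodesics on non-compact Riemannian manifolds}, Math. Z. \textbf{159} (1978), 249--258.

\bibitem{Thorpe} J. A. Thorpe, \emph{The zeros of nonnegative curvature operators}, J. Differential Geom. \textbf{5} (1971), 113--125.

\end{thebibliography}

\end{document}
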